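\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\mC}{mC}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\newcommand{\QM}{\mathrm{QM}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Macdonald polynomials and rational curves]{Macdonald polynomials count rational curves\\ in flag varieties}
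\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give one formula for the Macdonald polynomials of every reduced root system. It expresses $P_\lambda$ as a sum, over all degrees, of Euler characteristics attached to the spaces of maps from $\PP^1$ to a flag variety. Constant maps contribute the Hall--Littlewood polynomial. Requiring $0\in\PP^1$ to land in a Schubert cell refines the formula: in type $A$ this produces the ASEP polynomials and the quasisymmetric Macdonald polynomials. We also extend a theorem of Braverman, Finkelberg and Shiraishi from $SL_n$ to all simple groups, which establishes a motivic version of their conjecture.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Macdonald polynomials} $P_\lambda(x;q,t)$ \cite{Mac} are Weyl group invariant orthogonal polynomials attached to a root system. They specialize to Hall--Littlewood polynomials at $q=0$ and to $q$-Whittaker polynomials at $t=0$. Each one is a sum of nonsymmetric pieces $F_\eta$, indexed by the Weyl group orbit of $\lambda$. In type $A$ these pieces are the \emph{ASEP polynomials}, which govern the multispecies exclusion process on a ring \cite{CGW,CMW}.

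Type $A$ has a rich supply of formulas, including the fillings of Haglund, Haiman and Loehr \cite{HHL} and the multiline queues of Corteel, Mandelshtam and Williams \cite{CMW}. Corteel, Haglund, Mandelshtam, Mason and Williams \cite{CHMMW} used the latter to obtain compact formulas. They also grouped the $F_\eta$ into \emph{quasisymmetric Macdonald polynomials} $G_\gamma$, and asked how these relate to other known objects. For a general root system one has the alcove walk formula of Ram and Yip \cite{RY}.

On the geometric side, both specializations are understood in all types. The case $q=0$ is described by differential forms on the flag variety, and its nonsymmetric refinement by motivic Chern classes of Schubert cells \cite{AMSS,MS}. The case $t=0$ is described by sections of line bundles on spaces of quasimaps \cite{BF,Kato}. For both parameters together, Braverman, Finkelberg and Shiraishi \cite{BFS} treated $SL_n$. They obtained a multiple of $P_\lambda$ as a limit of Euler characteristics on Laumon's resolution of the space of quasimaps. No such resolution is available for a general group, and they conjectured an extension in terms of perverse coherent sheaves.

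In this paper we work directly with the open space of maps, so that no resolution is needed. Our main result, Theorem~\ref{thm:main}, says that for every simple group
\[
P_\lambda(x;q,t)=\sum_{d}\chi\bigl(\mC(\text{maps $\PP^1\to G/\mathsf P$ of degree $d$})\otimes\OO(\lambda)\bigr),
\]
where $\mC$ is the motivic Chern class. There is no normalizing factor. Imposing a Schubert condition at $0\in\PP^1$ gives $F_\eta$. Our second result, Corollary~\ref{cor:IC}, extends the limit formula of \cite{BFS} to every simple group and every dominant weight, simply laced or not. Our third, Corollary~\ref{cor:qsym}, identifies $G_\gamma$ with the maps that send $0$ into a natural locus of flags. This gives one answer to the question of \cite{CHMMW}.

Localization on quasimap spaces, and the use of residues along multiple covers of torus invariant curves, go back to Givental \cite{Giv}; see also \cite{GL,BF,BFS}. Here the residues feed a non-archimedean estimate. It shows that the sum over all degrees converges, and that its local part is a factor of the Macdonald weight function. Orthogonality then follows by inspection. We do not prove the conjecture of \cite{BFS} in its original formulation, since we use motivic Chern classes in place of perverse coherent sheaves. Our formulas also have signs, so they do not settle any positivity conjecture.

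Section~\ref{sec:def} fixes notation. Section~\ref{sec:main} states and proves the main formula. Section~\ref{sec:full} passes to the full flag variety and to intersection cohomology. Section~\ref{sec:qsym} treats the quasisymmetric case and lists some open problems.

\section{Definitions}\label{sec:def}

Let $G$ be a simply connected simple complex group, with maximal torus $T$, Borel subgroup $B$, positive roots $R_+$ and Weyl group $W$. Let $\Lambda\supset Q$ be the weight and root lattices, and let $\omega_i$ be the fundamental weights. Put $\rho=\sum_i\omega_i$ and $h_\alpha=\la\rho,\alpha^\vee\ra$. We write $z^\nu$ for the character $\nu$ of $T$, and we set $x^\nu=z^{-\nu}$. The action of $w\in W$ on a function is written $w[f]$, so that $w[z^\nu]=z^{w\nu}$. We use the symbols $(a;q)_\infty=\prod_{j\ge0}(1-aq^j)$ and $(a;q)_k=(a;q)_\infty/(aq^k;q)_\infty$ for $k\in\ZZ$.

Fix a dominant weight $\lambda$. Call $\nu$ \emph{lower} if it lies in $\lambda+Q$ and in the convex hull of $W\lambda$, but not in $W\lambda$. Let $\CT$ denote the coefficient of $x^0$, and let
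\[
\Gamma=\prod_{\alpha\in R_+}\frac{(x^\alpha;q)_\infty\,(qx^{-\alpha};q)_\infty}{(tx^\alpha;q)_\infty\,(tqx^{-\alpha};q)_\infty}\ \in\ \ZZ[\Lambda][[q,t]]
\]
be Cherednik's weight function.

\begin{definition}\label{def:F}
For $\eta\in W\lambda$, let $F_\eta$ be the unique polynomial of the form $x^\eta+\sum_{\nu\text{ lower}}c_\nu x^\nu$ such that $\CT(F_\eta\,x^{-\nu}\,\Gamma)=0$ for every lower $\nu$.
\end{definition}

The matrix $\CT(x^{\nu-\nu'}\Gamma)$ is unitriangular modulo $(q,t)$, so $F_\eta$ exists and is unique. By \cite[Chapter 5]{Mac}, the $F_\eta$ span the same space as the nonsymmetric Macdonald polynomials $E_\eta$ with $\eta\in W\lambda$. Moreover $F_\lambda=E_\lambda$ and $P_\lambda=\sum_{\eta\in W\lambda}F_\eta$.

Next we describe the spaces of curves. Let $I$ be a nonempty set of nodes of the Dynkin diagram, and suppose that $\lambda=\sum_{i\in I}\lambda_i\omega_i$. Let $V_i$ be the $i$th fundamental representation, with highest weight vector $v_i$. The orbit of $o=([v_i])_{i\in I}$ is a flag variety $X=G/\mathsf P\subset\prod_{i\in I}\PP(V_i)$. Let $R'\subset R_+$ be the set of roots outside the Levi subgroup of $\mathsf P$, and let $U$ be the unipotent group with roots $-R'$. The cotangent weights of $X$ at $o$ are the $z^\alpha$ with $\alpha\in R'$. Put
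\[
\sigma_0=\sum_{\alpha\in R'}\alpha^\vee,\qquad \kappa=\la2\rho,\sigma_0\ra .
\]
Then $\la\alpha,\sigma_0\ra$ is positive on $R'$ and zero on $R_+\setminus R'$. The stabilizer of $\sigma_0$ in $W$ fixes $\lambda$, so
\begin{equation}\label{eq:vertex}
\la\nu,w\sigma_0\ra<\la\lambda,\sigma_0\ra\qquad\text{for all $\nu\neq w\lambda$ in the convex hull of $W\lambda$.}
\end{equation}

\begin{definition}
Let $d\in\ZZ_{\ge0}^I$ and $|d|=\sum d_i$. A \emph{quasimap} of degree $d$ is a tuple $f=(f_i)_{i\in I}$ of nonzero polynomials $f_i\in V_i\otimes\CC[u]$ of degree at most $d_i$, each taken up to a scalar, such that $f(u)\in X$ for general $u$. Viewing $f_i$ as a section of $V_i\otimes\OO(d_i)$ on $\PP^1$, we say that $f$ has a \emph{defect} at any point where some $f_i$ vanishes.
\end{definition}

Quasimaps of degree $d$ form a projective variety $\QM_d$ \cite{FM}. Those with no defect form the smooth open subset $M_d$ of maps $\PP^1\to X$. For $Y\subset X$ let
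\[
M_d(Y)=\{f\in M_d: f(0)\in Y\}.
\]
The embedding of $\QM_d$ in a product of projective spaces gives a line bundle $\OO(\lambda)$ of multidegree $(\lambda_i)$.

The torus $\TT=T\times\CC^\times$ acts on $\QM_d$, where $\CC^\times$ gives weight $q^j$ to the coefficient of $u^j$. The fixed points are $p(w,e)=(u^{e_i}\,wv_i)_{i\in I}$, where $wo$ is a $T$-fixed point of $X$ and $0\le e\le d$. The fiber of $\OO(\lambda)$ at $p(w,e)$ has character $x^{w\lambda}q^{\la\lambda,e\ra}$, where $\la\lambda,e\ra=\sum\lambda_ie_i$.

Finally we recall the \emph{equivariant motivic Chern class} \cite{BSY,FRW,AMSS}, with the usual parameter $y$ set to $-t$. To a map $S\to Z$ of quasiprojective $\TT$-varieties it assigns a class $\mC(S)\in K^\TT_0(Z)[t]$ of equivariant coherent sheaves. This class is additive in $S$, multiplicative for products, and compatible with proper pushforward. If $S=Z$ is smooth, it equals $\lambda_{-t}(\Omega_Z)=\sum_k(-t)^k[\Omega^k_Z]$. For a smooth map $\phi$ one has $\mC(\phi^{-1}S)=\lambda_{-t}(\Omega_\phi)\,\phi^*\mC(S)$.

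\begin{definition}
For a locally closed $T$-stable subset $Y\subset X$, let
\[
\chi_d(Y)=\chi\bigl(\QM_d,\ \mC(M_d(Y))\otimes\OO(\lambda)\bigr)\ \in\ \ZZ[q^{\pm1},t][\Lambda].
\]
\end{definition}

\section{A geometric formula for Macdonald polynomials}\label{sec:main}

For $\eta=w\lambda$, let $Y_\eta=Bwo$ be the corresponding Schubert cell.

\begin{theorem}\label{thm:main}
Let $\lambda\ne0$ be dominant and let $I=\{i:\lambda_i>0\}$. For each $\eta\in W\lambda$, only powers $q^j$ with $j\ge|d|/\kappa$ occur in $\chi_d(Y_\eta)$, and
\[
F_\eta(x;q,t)=\sum_d\chi_d(Y_\eta),\qquad\qquad P_\lambda(x;q,t)=\sum_d\chi_d(X).
\]
\end{theorem}

\begin{example}
Take $G=SL_2$ and $\lambda=(2,0)$, so that $X=\PP^1$. The cell $Y_{(2,0)}$ is a point, and
\[
F_{(2,0)}=x_1^2+\frac{q(1-t)}{1-qt}\,x_1x_2 .
\]
The constant map gives $x_1^2$. The maps of degree one sending $0$ to $o$ are $(a_0+a_1u)v_1+b_1u\,v_1'$ with $a_0b_1\neq0$, where $v_1'$ is the lowest weight vector. They form the complement of two lines in $\PP^2$. Their class is $(1-t)(1-t\,\OO(-1))\,\OO(-2)$, in which the last factor is the ideal of $a_0b_1$. After twisting by $\OO(2)$ we get $(1-t)$ times the weight $qx_1x_2$ of $a_0b_1$. This is the next term of the series.
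\end{example}

The rest of this section is devoted to the proof. Lemmas~\ref{lem:bound} to~\ref{lem:support} hold for every $I$, with no assumption that the $\lambda_i$ are positive.

\subsection{Local multiplicities}

Suppose that $\TT$ has finitely many fixed points on $Z$. By the localization theorem \cite{Tho}, we can write $\mC(S)=\sum_p m_p(S)[\OO_p]$ with $m_p(S)$ a rational function on $\TT$. The multiplicities $m_p$ are local on $Z$ and multiplicative for products. Under a smooth map they acquire a factor $(1-t\theta)/(1-\theta)$ for each relative cotangent weight $\theta$.

A \emph{monomial valuation} is a valuation of $\QQ(q,t)(T)$ that is trivial on $\QQ(t)$ and sends a Laurent polynomial in $q,z$ to the least value of a fixed real linear form on its exponents. For a real coweight $\sigma$ we use two of them:
\[
v_\sigma(q^jz^\nu)=j+\la\nu,\sigma\ra,\qquad \ord_\sigma(q^jz^\nu)=\la\nu,\sigma\ra.
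\]
If $\ord_\sigma f\ge0$, the \emph{limit of $f$ in direction $\sigma$} is its image in the residue field of $\ord_\sigma$. The next lemma is a form of known results \cite{Web,FRW}.

\begin{lemma}\label{lem:bound}
\begin{enumerate}
\item[(a)] Every monomial valuation is nonnegative on $m_p(S)$.
\item[(b)] Suppose that $Z$ is affine and that a cocharacter $\sigma$ of $T$ has nonnegative weights on $\CC[Z]$. If $S\subset Z$ does not meet $Z^\sigma$, then $\ord_\sigma m_p(S)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By resolution of singularities we may assume that $S$ is smooth and proper over $Z$. The Lefschetz formula writes $m_p(S)$ as a sum of integrals over the fixed components lying above $p$. A normal direction with weight $\theta$ and Chern root $c$ contributes $t+(1-t)/(1-\theta e^c)$. Each Taylor coefficient of this in $c$ is a polynomial in $1/(1-\theta)$, and $1/(1-\theta)$ has nonnegative valuation.

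(b) We may assume that $S$ is smooth. Choose a smooth equivariant partial compactification $\bar S$, proper over $Z$, whose boundary $\bigcup D_k$ has simple normal crossings. We may also assume that the ideal of $Z^\sigma$ becomes invertible on $\bar S$. Let $F$ be a fixed component above $p$. Along $F$ this ideal is generated by a function of positive $\sigma$-weight, and it is supported on the boundary. So some $D_k\supset F$ has a conormal weight $\theta$ with $\ord_\sigma\theta>0$. By inclusion--exclusion over the boundary, this direction contributes $(1-t)\theta e^c/(1-\theta e^c)$. All Taylor coefficients of this factor have positive order, and the other factors have nonnegative order.
\end{proof}

Let $Z_d\subset\QM_d$ consist of the quasimaps with no defect at $0$ and with $f(0)=o$. This is an affine variety whose only fixed point is $p(1,0)$. Its coordinates have weights $q^jz^\nu$, where $j\ge1$ and $\nu$ is a sum of positive roots, possibly empty. Define
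\[
J_d(z;q,t)=m_{p(1,0)}(Z_d\cap M_d),\qquad K_{w,e}(Y)=m_{p(w,e)}\bigl(M_e(Y)\subset \QM_e\bigr).
\]
We have $J_0=1$. For $d\neq0$, every point of $Z_d^{\sigma_0}$ has a defect, so
\begin{equation}\label{eq:vanish}
\ord_{\sigma_0}J_d>0\qquad(d\ne0).
\end{equation}

The point $p(w,e)\in\QM_e$ has an affine neighborhood $A_{w,e}$, consisting of the quasimaps with no defect at $\infty$ and with $f(\infty)\in wUo$. It is the $w$-translate of $U\times Z_e'$, where $Z'_e$ is the image of $Z_e$ under $u\mapsto1/u$. Hence
\begin{equation}\label{eq:KX}
K_{w,e}(X)=w\bigl[C(z)\,J_e(z;q^{-1},t)\bigr],\qquad C(z)=\prod_{\alpha\in R'}\frac{1-tz^\alpha}{1-z^\alpha}.
\end{equation}

\begin{lemma}\label{lem:factor}
Near $p(w,e)$, the variety $\QM_d$ is equivariantly \'etale isomorphic to $A_{w,e}\times wZ_{d-e}$, and $M_d(Y)$ corresponds to $M_e(Y)\times w(Z_{d-e}\cap M_{d-e})$. Consequently
\begin{equation}\label{eq:loc}
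\chi_d(Y)=\sum_{wo}\ \sum_{0\le e\le d}x^{w\lambda}\,q^{\la\lambda,e\ra}\,K_{w,e}(Y)\;w[J_{d-e}].
\end{equation}
\end{lemma}

\begin{proof}
This is the factorization property of \cite{FM,BFGM}. We recall the construction in order to keep track of $f(0)$. We may take $w=1$. A quasimap near $p(1,e)$ has the form $f_i=a_i\,n\,v_i$. Here $a_i$ is a nonzero section of $\OO(d_i)$, and $n$ is a $U$-valued rational function that is regular away from the zeros of $a=(a_i)$.

Suppose that $a=a'a''$, where $a'$ and $a''$ have degrees $e$ and $d-e$, have disjoint zeros, and satisfy $a''(0)\ne0$. Choosing such a factorization is an \'etale base change. Apply partial fractions along the central series of $U$. This gives unique $n'$ and $n''$, with poles only at the zeros of $a'$ and of $a''$ respectively, such that:
\begin{itemize}
\item $n(n')^{-1}$ is regular at the zeros of $a'$ and at $0$, where it equals $1$;
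\item $n(n'')^{-1}$ is regular at the zeros of $a''$, and $n''(0)=1$.
\end{itemize}
The same procedure recovers $n$ from $n'$ and $n''$, and both directions work in families. So $f$ corresponds to the pair of quasimaps $(a',n')$ and $(a'',n'')$, the second of which lies in $Z_{d-e}$. Left multiplication by a regular $U$-valued function preserves defects. By the first normalization, it also preserves the value at $0$. Formula \eqref{eq:loc} now follows from the localization theorem.
\end{proof}

\subsection{The residue recursion}

Set
\[
\Delta(z)=\prod_{\beta\in R'}\frac{(tqz^\beta;q)_\infty}{(qz^\beta;q)_\infty},\qquad
\Delta_{\alpha,r}(z)=\prod_{\beta\in R'}\frac{(tqz^\beta;q)_{r\la\beta,\alpha^\vee\ra}}{(qz^\beta;q)_{r\la\beta,\alpha^\vee\ra}}
\]
for $\alpha\in R'$ and $r\ge1$. Let $\Theta_{\alpha,r}$ be the hypersurface $q^rz^\alpha=1$. On it we have $s_\alpha z=q^{r\alpha^\vee}z$. Since $\Delta_{\alpha,r}(z)=\Delta(z)/\Delta(q^{r\alpha^\vee}z)$, it follows that
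\begin{equation}\label{eq:Deltarec}
\Delta-\Delta_{\alpha,r}\;s_\alpha[\Delta]\quad\text{has no pole along $\Theta_{\alpha,r}$.}
\end{equation}
Put $e(\alpha,r)=(r\la\omega_i,\alpha^\vee\ra)_{i\in I}$, and let $J_d=0$ when some $d_i$ is negative.

\begin{proposition}\label{prop:res}
As a function of $z$, $J_d$ has at most simple poles, and they lie on the hypersurfaces $\Theta_{\alpha,r}$. The function $J_d-\Delta_{\alpha,r}\,s_\alpha[J_{d-e(\alpha,r)}]$ has no pole along $\Theta_{\alpha,r}$.
\end{proposition}

\begin{proof}
Let $\Theta\subset\TT$ be an irreducible hypersurface on which $q$ is not constant. Let $H$ be the smallest closed subgroup containing $\Theta$. After localizing at $\Theta$, every equivariant class is pushed forward from the $H$-fixed locus \cite{Tho}.

Write a point of $Z_d$ as $(a,n)$ with $a_i(0)=1$ and $n(0)=1$. The Taylor coefficients of $a_i-1$ have weights $q^j$. Those of $\log n$ have weights $q^jz^\alpha$, with $j\geq 1$ and $\alpha\in R'$. No $q^j$ is trivial on $H$, and at most one $q^jz^\alpha$ is. So $Z_d^H$ is a point, and $J_d$ is regular along $\Theta$, unless $\Theta\subset\Theta_{\alpha,r}$ and $e:=e(\alpha,r)\le d$. In that case $Z^H_d$ is the line
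\[
L=\{\exp(c\,u^rE_{-\alpha})\,o:\ c\in\CC\},
\]
where $E_{-\alpha}$ is a root vector. The coordinate $c$ has weight $\theta=q^rz^\alpha$. Thus $J_d=\varphi/(1-\theta)$, with $\varphi$ regular along $\Theta$.

First let $d=e$. A point $f\in L$ with $c\neq0$ has no defect. So it is a smooth point of $Z_e$, with tangent space $H^0(f^*T_X(-0))$. The corresponding $H^1$ vanishes because $T_X$ is globally generated. The bundle $f^*T_X$ is filtered by line bundles of degrees $r\la\beta,\alpha^\vee\ra$, for $\beta\in R'$. Hence the cotangent character at $f$ is
\[
\sum_{\beta\in R'}\ \sum_{j=1}^{r\la\beta,\alpha^\vee\ra}q^jz^\beta,
\]
where $\sum_{j=1}^{k}$ means $-\sum_{j=k+1}^0$ when $k<0$. Only the weight $\theta$ is trivial on $\Theta$, and it is cotangent to $L$. The self-intersection formula on $L\setminus\{0\}$ now gives $\varphi=(1-\theta)\Delta_{\alpha,r}$ on $\Theta$. This proves the claim for $d=e$.

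For general $d$, the closure $\bar L\subset\QM_d$ joins $p(1,0)$ to $p(s_\alpha,e)$. By Lemma~\ref{lem:factor}, a neighborhood of the second point looks like the $s_\alpha$-translate of $U\times Z'_e\times Z_{d-e}$. By the description of fixed loci above, $H$ fixes one line in the middle factor and one point in each of the other two. Hence $\bar L$ is a connected component of $\QM_d^H$, and $s_\alpha[J_{d-e}]$ is regular along $\Theta$. The contribution of a connected component to $\chi(\mC(M_d))$ is regular along $\Theta$. Therefore
\[
C\,J_d+K_{s_\alpha,e}(X)\;s_\alpha[J_{d-e}]
\]
has no pole there. Subtract $s_\alpha[J_{d-e}]$ times the same expression for $d=e$, and divide by $C$. We find that $J_d-J_e\,s_\alpha[J_{d-e}]$ has no pole along $\Theta$, which completes the proof.
\end{proof}

\subsection{Summing over all degrees}

We now show that the recursion forces the sum of the $J_d$ to converge, and that it determines this sum.

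Let $\mathcal R$ be the ring of series $\sum_{\nu\in Q}c_\nu z^\nu$ with $c_\nu\in\QQ(t)((q))$ such that $\val(c_\nu)+\la\nu,\sigma\ra\to\infty$ for every real coweight $\sigma$. Here $\val$ is the $q$-adic valuation. The valuations $v_\sigma$ extend to $\mathcal R$, and $\mathcal R$ is complete for this family.

Put $\Pi=\prod_{\beta\in R'}(qz^\beta;q)_\infty\in\mathcal R$. Call $f\in\Pi^{-1}\mathcal R$ \emph{bounded} if $v_\sigma(f)\ge0$ for all $\sigma$. Call it \emph{small} if in addition $\Pi f$ involves only $z^\nu$ with $\la\nu,\sigma_0\ra>0$. By Lemma~\ref{lem:bound}, \eqref{eq:vanish} and Proposition~\ref{prop:res}, $J_d$ is small for $d\ne0$. The function $\Delta-1$ is also small. For bounded $f$ define
\[
N(\sigma)=\sum_{\beta\in R_+}\max\bigl(0,-\la\beta,\sigma\ra\bigr),\qquad
\omega(f)=\inf_\sigma\bigl(\kappa\,v_\sigma(f)+N(\sigma)\bigr)\in[0,\infty].
\]

\begin{lemma}\label{lem:contract}
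Let $f$ be small. Suppose that for all $\alpha\in R'$ and $r\ge1$ there is a bounded $f_{\alpha,r}$ such that $f-\Delta_{\alpha,r}\,s_\alpha[f_{\alpha,r}]$ has no pole along $\Theta_{\alpha,r}$. Then
\[
\omega(f)\ \ge\ \inf_{\alpha,r}\bigl(\omega(f_{\alpha,r})+rh_\alpha\bigr).
\]
\end{lemma}

\begin{proof}
Fix $\sigma$. In a complete algebraically closed valued extension of $\QQ(t)((q))$, choose a point $z$ of $T$ at which evaluation induces $v_\sigma$. Then a monomial $q^jz^\nu$ with $\nu\ne0$ either has nonzero valuation or has residue transcendental over $\QQ(t)$.

Consider $g(s)=f(z\,\sigma_0(s))$. This function is meromorphic on the affine line and vanishes at $0$. It has Gauss norm at most $1$ on every circle about $0$. Its poles are simple. They lie at the solutions $s_0$ of $q^rz^\alpha s_0^{k}=1$, where $k=\la\alpha,\sigma_0\ra$. For such a solution put
\[
\epsilon=\val(s_0),\qquad y=z\,\sigma_0(s_0)\in\Theta_{\alpha,r},\qquad \sigma'=s_\alpha(\sigma+\epsilon\sigma_0).
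\]
Let $\mathrm{Res}(s_0)$ be the value of $(1-q^rz^\alpha)f$ at the point $y$.

We first bound this value. If $\nu$ is not proportional to $\alpha$, then $(y^\nu)^k$ is a power of $q$ times a nontrivial monomial in $z$. So $1-q^jy^\nu$ and $1-tq^jy^\nu$ both have valuation $\min(0,\val(q^jy^\nu))$. Also $y^\alpha=q^{-r}$. It follows that $(1-q^rz^\alpha)\Delta_{\alpha,r}$ takes a unit value at $y$, and that $\val\Pi(s_\alpha y)=v_{\sigma'}(\Pi)$. An element of $\mathcal R$ takes a value of valuation at least its $v_{\sigma'}$ at the point $s_\alpha y$. Hence
\begin{equation}\label{eq:resbound}
\val\mathrm{Res}(s_0)\ \ge\ v_{\sigma'}(f_{\alpha,r})\ \ge\ 0 .
\end{equation}

Subtract from $g$ the terms
\[
\frac{\mathrm{Res}(s_0)}{k}\cdot\frac{s/s_0}{1-s/s_0}
\]
for all poles with $|s_0|\le\varrho$. The remainder is analytic on the disc of radius $\varrho$, has norm at most $1$ there, and vanishes at $0$. So its value at $1$ has norm at most $1/\varrho$. Letting $\varrho\to\infty$ gives
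\[
f(z)=\sum_{s_0}\frac{\mathrm{Res}(s_0)}{k\,(s_0-1)}.
\]
We have $\val(s_0-1)=\min(0,\epsilon)$. By \eqref{eq:resbound},
\begin{equation}\label{eq:step}
v_\sigma(f)\ \ge\ \inf_{s_0}\bigl(\max(0,-\epsilon)+v_{\sigma'}(f_{\alpha,r})\bigr).
\end{equation}

It remains to compare $N(\sigma')$ with $N(\sigma)$. Since $\sigma_0$ is dominant, $N(\sigma+\epsilon\sigma_0)\le N(\sigma)+\kappa\max(0,-\epsilon)$. The function $N(\sigma)+\la\rho,\sigma\ra$ is $W$-invariant, and $\sigma'=\sigma+\epsilon\sigma_0+r\alpha^\vee$. Therefore
\[
N(\sigma')\le N(\sigma)+\kappa\max(0,-\epsilon)-rh_\alpha .
\]
Together with \eqref{eq:step}, this proves the lemma.
\end{proof}

\begin{proposition}\label{prop:sum}
We have $v_0(J_d)\ge|d|/\kappa$, and $\sum_dJ_d=\Delta$.
\end{proposition}

\begin{proof}
We have $\omega(J_0)=0$ and $rh_\alpha\ge|e(\alpha,r)|$. So Proposition~\ref{prop:res} and Lemma~\ref{lem:contract} give $\omega(J_d)\ge|d|$ by induction. Taking $\sigma=0$ proves the first statement.

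The same bound shows that $\sum_d\Pi J_d$ converges in $\mathcal R$. The function $f=\sum_dJ_d-\Delta$ is therefore small. By Proposition~\ref{prop:res} and \eqref{eq:Deltarec}, it satisfies the hypothesis of Lemma~\ref{lem:contract} with every $f_{\alpha,r}$ equal to $f$. Thus $\omega(f)\ge\omega(f)+1$. This forces $\omega(f)=\infty$, so $f=0$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}}

The product $\Delta$ cancels exactly the factors of $\Gamma$ that would obstruct orthogonality.

\begin{lemma}\label{lem:support}
Let $Y$ be $B$-stable. Then $x^{w\lambda}K_{w,e}(Y)\,w[\Delta]\,\Gamma$ lies in $\ZZ[\Lambda][[q,t]]$, and it involves only $x^\nu$ with $\la\nu,w\sigma_0\ra\ge\la\lambda,\sigma_0\ra$.
\end{lemma}

\begin{proof}
Give $x^\nu$ the \emph{level} $\la\nu,w\sigma_0\ra$. The group $wUw^{-1}\cap B$ acts freely on $A_{w,e}$ and preserves $M_e(Y)$. A slice for this action is the product of $wZ'_e$ with the part of $wUw^{-1}$ that has negative roots. Hence
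\[
K_{w,e}(Y)=K'\prod_{\beta\in R_+\cap(-wR')}\frac{1-tx^\beta}{1-x^\beta},
\]
where $K'$ is a multiplicity on the slice. The weights of the coordinates on the slice show that
\[
K'=\frac{n}{\prod_{\beta\in R_+\cap wR'}(1-x^\beta)\ \prod_k(1-q^{j_k}x^{\nu_k})}.
\]
Here $n$ is a Laurent polynomial with integer coefficients, each $j_k\ge1$, and each $x^{\nu_k}$ has nonnegative level. By Lemma~\ref{lem:bound}(a), every monomial of $n$ has nonnegative level and a nonnegative power of $q$.

The factors of $\Gamma$ involving negative levels are those with $\beta\in-wR'$. They are $(qx^\beta;q)_\infty/(tqx^\beta;q)_\infty$ for every such $\beta$, together with $(1-x^\beta)/(1-tx^\beta)$ when $\beta$ is positive. The former cancel against $w[\Delta]$, and the latter cancel against the displayed factors of $K_{w,e}(Y)$. The first product in the denominator of $K'$ cancels against the numerator of $\Gamma$. What is left is $x^{w\lambda}$ times a series with only nonnegative levels.
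\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Y=Y_\eta$. Since $\la\lambda,e\ra\ge|e|$, Lemma~\ref{lem:bound}(a) and Proposition~\ref{prop:sum} show that every term of \eqref{eq:loc} has $v_0\ge|d|/\kappa$. This proves the first assertion, and it gives
\begin{equation}\label{eq:total}
F:=\sum_d\chi_d(Y)=\sum_{wo}\sum_e q^{\la\lambda,e\ra}\,x^{w\lambda}\,K_{w,e}(Y)\,w[\Delta].
\end{equation}
We check that $F$ satisfies Definition~\ref{def:F}.

\emph{Support.} Apply Lemma~\ref{lem:bound}(a) to \eqref{eq:loc} in every direction. This shows that the exponents of $\chi_d(Y)$ lie in the convex hull of $W\lambda$. They also lie in $\lambda+Q$.

\emph{Leading terms.} By \eqref{eq:vertex}, the coefficient of $x^{w\lambda}$ in $\chi_d(Y)$ is the limit of $x^{-w\lambda}\chi_d(Y)$ in direction $w\sigma_0$. Only the terms of \eqref{eq:loc} indexed by $wo$ can contribute to this limit. By \eqref{eq:vanish}, we must have $e=d$. For $d\neq0$, every point of $A_{w,d}$ fixed by $w\sigma_0$ has a defect, so the limit is zero by Lemma~\ref{lem:bound}(b). For $d=0$, the same lemma applies to $Y\setminus\{wo\}$. The limit is then $1$ if $wo\in Y$, and $0$ otherwise. So $F$ is $x^\eta$ plus a combination of lower monomials.

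\emph{Orthogonality.} Let $\nu$ be lower. By Lemma~\ref{lem:support} and \eqref{eq:vertex}, no term of \eqref{eq:total} contains $x^\nu$ after multiplication by $\Gamma$. Thus $\CT(Fx^{-\nu}\Gamma)=0$.

Hence $F=F_\eta$. Summing over the Schubert cells gives the formula for $P_\lambda$.
\end{proof}

\section{The full flag variety and intersection cohomology}\label{sec:full}

In this section $X=G/B$ and $\lambda$ is any dominant weight. We identify degrees with sums of positive coroots, so that $e(\alpha,r)=r\alpha^\vee$.

\begin{theorem}\label{thm:full}
The sum $\sum_d\chi_d(G/B)$ converges in the $(q,t)$-adic topology to $P_\lambda(x;q,t)$.
\end{theorem}

For regular $\lambda$ this is Theorem~\ref{thm:main}. Otherwise the factor $q^{\la\lambda,e\ra}$ no longer ensures convergence, and we need more information about $J_e(z;q^{-1},t)$. Let $\JJ(\xi;z;q,t)=\sum_dJ_d\,\xi^d$, and set
\[
a(\zeta)=\sum_{k\ge0}\frac{(tq;q)_k}{(q;q)_k}\,\zeta^k=\frac{(tq\zeta;q)_\infty}{(\zeta;q)_\infty},\qquad
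\bar a(\zeta)=a(\zeta)\big|_{q\to q^{-1}}=\frac{(q\zeta;q)_\infty}{(t\zeta;q)_\infty},\qquad
\zeta_\alpha=t^{h_\alpha-1}\xi^{\alpha^\vee}.
\]

\begin{lemma}\label{lem:wall}
\begin{enumerate}
\item[(a)] The limit of $\JJ$ in a generic direction $\sigma$ is $\prod a(t\zeta_\alpha)/a(\zeta_\alpha)$, where the product is over the $\alpha\in R_+$ with $\la\alpha,\sigma\ra<0$.
\item[(b)] We have
\[
\JJ(\xi;z;q^{-1},t)=\JJ(t^{2\rho}\xi;z^{-1};q,t^{-1})\prod_{\alpha\in R_+}\frac{\bar a(t\zeta_\alpha)}{\bar a(\zeta_\alpha)},
\]
where $(t^{2\rho}\xi)^d=t^{\la2\rho,d\ra}\xi^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider series in $\xi$ whose coefficients have nonnegative order in every direction and satisfy the recursion of Proposition~\ref{prop:res}. Such a series is determined by its limit in one generic direction. Indeed, a lowest coefficient of the difference of two of them has no poles. It is therefore constant in $z$, and hence zero.

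(a) For dominant $\sigma$ the limit is $1$, by \eqref{eq:vanish}. Now cross the wall of a root $\alpha=w\alpha_i>0$, leaving the chamber indexed by $w$. The limit of $\JJ$ in a generic direction on this wall is a function of $y=z^\alpha$. The positive roots that are negative on the wall have sum $\rho-w\rho$, and $\la\rho-w\rho,\alpha^\vee\ra=h_\alpha-1$. So $\xi^{r\alpha^\vee}\Delta_{\alpha,r}$ has limit
\[
\zeta_\alpha^r\,\frac{(tqy;q)_{2r}}{(qy;q)_{2r}}.
\]
Thus the limit of $\JJ$ on the wall satisfies the recursion for $SL_2$, in the variables $\zeta_\alpha$ and $y$. So does
\[
S=\sum_{k\ge0}\frac{(tq;q)_k\,(tqy;q)_k}{(q;q)_k\,(qy;q)_k}\,\zeta_\alpha^k,
\]
as one checks by comparing residues at $y=q^{-r}$. By uniqueness, the limit on the wall is $S$ times a series independent of $y$. Since $S$ equals $a(\zeta_\alpha)$ at $y=0$ and $a(t\zeta_\alpha)$ at $y=\infty$, part (a) follows by induction.

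(b) We have $\Delta_{\alpha,r}(z;q^{-1},t)=t^{2rh_\alpha}\Delta_{\alpha,r}(z^{-1};q,t^{-1})$. So both sides satisfy the recursion with parameters $(q^{-1},t)$. By (a), they have the same limit in an antidominant direction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
By \eqref{eq:KX} and \eqref{eq:loc},
\[
\sum_d\chi_d(X)\,\xi^d=\sum_{w\in W}w\bigl[x^\lambda\,C(z)\,\JJ(q^\lambda\xi;z;q^{-1},t)\,\JJ(\xi;z;q,t)\bigr].
\]
By Proposition~\ref{prop:sum}, the last factor converges at $\xi=1$ to $\Delta$. Rewrite the other factor $\JJ$ using Lemma~\ref{lem:wall}(b). The series $\JJ(t^{2\rho}q^\lambda\xi;z^{-1};q,t^{-1})$ converges $q$-adically at $\xi=1$, again by Proposition~\ref{prop:sum}. The coefficients of
\[
\frac{\bar a(t\zeta)}{\bar a(\zeta)}=\frac{(tq\zeta;q)_\infty(t\zeta;q)_\infty}{(t^2\zeta;q)_\infty(q\zeta;q)_\infty}
\]
tend to zero in $\ZZ[[q,t]]$. So the sum converges and \eqref{eq:total} holds. The support and orthogonality arguments then apply unchanged.

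The sum is $W$-invariant, so it remains to find the coefficient of $x^\lambda$. Multiply by $x^{-\lambda}$ and take the limit in direction $\sigma_0$. Only the $w$ that fix $\lambda$ contribute, and their inversions $\alpha$ satisfy $\la\lambda,\alpha^\vee\ra=0$. Using Lemma~\ref{lem:wall}(a) and the identity $a(\zeta)\bar a(\zeta)=1/((1-\zeta)(1-t\zeta))$, we obtain
\[
\sum_{w\lambda=\lambda}\ \prod_{\alpha>0,\ w\alpha<0}\frac{t\,(1-\zeta_\alpha)}{1-t^2\zeta_\alpha}.
\]
Every $w\neq1$ inverts a simple root $\alpha$, and for such a root $\zeta_\alpha=1$ at $\xi=1$. So the coefficient is $1$.
\end{proof}

To compare with \cite{BFS}, we now allow defects. Given integers $k_\alpha\ge0$ for $\alpha\in R_+$, there is a map
\[
M_{d-\sum k_\alpha\alpha^\vee}\times\prod_{\alpha\in R_+}\PP^{k_\alpha}\longrightarrow\QM_d .
\]
It multiplies $f_i$ by $\prod_\alpha b_\alpha^{\la\omega_i,\alpha^\vee\ra}$, where $b_\alpha$ is a polynomial of degree at most $k_\alpha$. Let $\IC_d$ be the sum of the motivic Chern classes of these maps, weighted by $t^{\sum k_\alpha(h_\alpha-1)}$. These weights are the ones given by the stalks of the intersection cohomology complex of $\QM_d$, which are computed in \cite{BFGM}.

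\begin{corollary}\label{cor:IC}
For every simple $G$ and every dominant $\lambda$, as all $d_i\to\infty$,
\[
\chi\bigl(\QM_d,\IC_d\otimes\OO(\lambda)\bigr)\ \longrightarrow\
H_0\prod_{\alpha\in R_+}\frac{(t^{h_\alpha};q)_{\la\lambda,\alpha^\vee\ra}}{(t^{h_\alpha-1}q;q)_{\la\lambda,\alpha^\vee\ra}}\;P_\lambda(x;q,t),
\]
where $H_0^{-1}=\prod_{\alpha\in R_+}(1-t^{h_\alpha})\prod_{h_\alpha>1}(1-t^{h_\alpha-1})$.
\end{corollary}

\begin{proof}
The maps above extend to the proper varieties obtained by replacing $M$ with $\QM$. The bundle $\OO(\lambda)$ pulls back to $\OO(\lambda)$ on the first factor and to $\OO(\la\lambda,\alpha^\vee\ra)$ on $\PP^{k_\alpha}$. Localization on projective space gives
\[
\sum_{k\ge0}\chi\bigl(\PP^k,\lambda_{-t}\Omega\otimes\OO(m)\bigr)\zeta^k=a(\zeta)\,\bar a(q^m\zeta)=\frac{(tq\zeta;q)_{m-1}}{(\zeta;q)_{m+1}} .
\]
So the generating function of the left side of the corollary is $\sum_d\chi_d(X)\xi^d$ times the product of these fractions, taken at $\zeta=\zeta_\alpha$ and $m=\la\lambda,\alpha^\vee\ra$. Every factor converges at $\xi=1$, except for $1/(1-\xi^{\alpha^\vee})$ with $\alpha$ simple. The limit of the coefficients is therefore the value of the remaining factors at $\xi=1$. Now apply Theorem~\ref{thm:full}.
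\end{proof}

\section{ASEP polynomials and quasisymmetric Macdonald polynomials}\label{sec:qsym}

Let $G=SL_n$, and let $\lambda$ be a partition with at most $n$ parts that is not a multiple of $(1^n)$. We regard characters as homogeneous polynomials of degree $|\lambda|$ in $x_1,\dots,x_n$.

The polynomials of Definition~\ref{def:F} are then the ASEP polynomials of \cite{CGW,CMW,CHMMW}. Indeed, the latter are obtained from $E_\lambda$ by the rule $F_{s_i\eta}=T_iF_\eta$ for $\eta_i>\eta_{i+1}$. The Hecke operator $T_i$ preserves the span of the $E_\eta$ and the span of the lower monomials. It also sends $x^\eta$ to $x^{s_i\eta}$ plus lower monomials.

A point of $X$ is a flag $V^{(1)}\supseteq V^{(2)}\supseteq\cdots$ in $\CC^n$ with $\dim V^{(k)}=\lambda'_k$. It lies in $Y_\eta$ when
\[
\eta_j=\#\{k:\ V^{(k)}\cap\CC^j\neq V^{(k)}\cap\CC^{j-1}\}\qquad\text{for all $j$.}
\]
Intersecting with the standard flag gives a complete flag in the subspace $V^{(1)}$. The position of $V^{(\bullet)}$ relative to this induced flag is the composition $\eta^+$ obtained by deleting the zeros of $\eta$. For a rearrangement $\gamma$ of the nonzero parts of $\lambda$, let $X_\gamma\subset X$ be the locus where this position is $\gamma$. It is locally closed, up to a finite decomposition into cells, and we extend $\chi_d$ to it by additivity.

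By definition, $G_\gamma=\sum_{\eta^+=\gamma}F_\eta$ \cite{CHMMW}. So Theorem~\ref{thm:main} gives the following.

\begin{corollary}\label{cor:qsym}
The quasisymmetric Macdonald polynomial is
\[
G_\gamma(x_1,\dots,x_n;q,t)=\sum_d\chi_d(X_\gamma).
\]
In particular, $G_\gamma(x;0,t)=\chi\bigl(X,\mC(X_\gamma)\otimes\OO(\lambda)\bigr)$.
\end{corollary}

We close with three questions. First, can $M_d(Y_\eta)$ be stratified so that the multiline queue formula of \cite{CMW} emerges term by term? The same stratification might give compact formulas in other types. Second, does $\IC_d$ compute the Euler characteristics of the perverse coherent sheaves in \cite{BFS}? If so, Corollary~\ref{cor:IC} would give their conjecture for dominant weights in its original form. Third, each $\chi_d(X)$ is a virtual character of $G$, so Theorem~\ref{thm:main} expands $P_\lambda$ in Schur functions. We do not know how to deduce from it Haglund's conjecture (see \cite{AHW}) that $J_\lambda(x;q,q^k)/(1-q)^{|\lambda|}$ is Schur positive, where $J_\lambda$ here denotes the integral form.

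\begin{thebibliography}{CHMMW}

\bibitem[AHW]{AHW} P.~Alexandersson, J.~Haglund and G.~Wang, \emph{On the Schur expansion of Jack polynomials}, arXiv:1805.00511.

\bibitem[AMSS]{AMSS} P.~Aluffi, L.~Mihalcea, J.~Sch\"urmann and C.~Su, \emph{Motivic Chern classes of Schubert cells, Hecke algebras, and applications to Casselman's problem}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{57} (2024).

\bibitem[BSY]{BSY} J.-P.~Brasselet, J.~Sch\"urmann and S.~Yokura, \emph{Hirzebruch classes and motivic Chern classes for singular spaces}, J. Topol. Anal. \textbf{2} (2010).

\bibitem[BF]{BF} A.~Braverman and M.~Finkelberg, \emph{Weyl modules and $q$-Whittaker functions}, Math. Ann. \textbf{359} (2014).

\bibitem[BFGM]{BFGM} A.~Braverman, M.~Finkelberg, D.~Gaitsgory and I.~Mirkovi\'c, \emph{Intersection cohomology of Drinfeld's compactifications}, Selecta Math. \textbf{8} (2002).

\bibitem[BFS]{BFS} A.~Braverman, M.~Finkelberg and J.~Shiraishi, \emph{Macdonald polynomials, Laumon spaces and perverse coherent sheaves}, Contemp. Math. \textbf{610} (2014).

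\bibitem[CGW]{CGW} L.~Cantini, J.~de Gier and M.~Wheeler, \emph{Matrix product formula for Macdonald polynomials}, J. Phys. A \textbf{48} (2015).

\bibitem[CHMMW]{CHMMW} S.~Corteel, J.~Haglund, O.~Mandelshtam, S.~Mason and L.~Williams, \emph{Compact formulas for Macdonald polynomials and quasisymmetric Macdonald polynomials}, arXiv:2004.11907.

\bibitem[CMW]{CMW} S.~Corteel, O.~Mandelshtam and L.~Williams, \emph{From multiline queues to Macdonald polynomials via the exclusion process}, Amer. J. Math. \textbf{144} (2022).

\bibitem[FRW]{FRW} L.~Feh\'er, R.~Rim\'anyi and A.~Weber, \emph{Motivic Chern classes and K-theoretic stable envelopes}, Proc. Lond. Math. Soc. \textbf{122} (2021).

\bibitem[FM]{FM} M.~Finkelberg and I.~Mirkovi\'c, \emph{Semi-infinite flags I. Case of global curve $\PP^1$}, Amer. Math. Soc. Transl. Ser.~2 \textbf{194} (1999).

\bibitem[Giv]{Giv} A.~Givental, \emph{Equivariant Gromov--Witten invariants}, Int. Math. Res. Not. (1996).

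\bibitem[GL]{GL} A.~Givental and Y.-P.~Lee, \emph{Quantum K-theory on flag manifolds, finite-difference Toda lattices and quantum groups}, Invent. Math. \textbf{151} (2003).

\bibitem[HHL]{HHL} J.~Haglund, M.~Haiman and N.~Loehr, \emph{A combinatorial formula for nonsymmetric Macdonald polynomials}, Amer. J. Math. \textbf{130} (2008).

\bibitem[Kat]{Kato} S.~Kato, \emph{Demazure character formula for semi-infinite flag varieties}, Math. Ann. \textbf{371} (2018).

\bibitem[Mac]{Mac} I.~G.~Macdonald, \emph{Affine Hecke algebras and orthogonal polynomials}, Cambridge University Press, 2003.

\bibitem[MS]{MS} L.~Mihalcea and C.~Su, \emph{Whittaker functions from motivic Chern classes}, Transform. Groups \textbf{27} (2022).

\bibitem[RY]{RY} A.~Ram and M.~Yip, \emph{A combinatorial formula for Macdonald polynomials}, Adv. Math. \textbf{226} (2011).

\bibitem[Tho]{Tho} R.~W.~Thomason, \emph{Une formule de Lefschetz en K-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. \textbf{68} (1992).

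\bibitem[Web]{Web} A.~Weber, \emph{Hirzebruch class and Bia{\l}ynicki-Birula decomposition}, Transform. Groups \textbf{22} (2017).

\end{thebibliography}

\end{document}
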